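\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\WW}{\mathcal{W}}
\begin{document}
\title{Cyclic coloring up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A cyclic coloring of a plane graph gives distinct colors to the vertices of each face.
It needs at least as many colors as the maximum face size $\Delta^*$,
and at least as many as a density $\Gamma$ defined by odd sets of faces.
We prove that $\max\{\Delta^*,\Gamma\}+C$ colors suffice for every plane graph, where $C$ is an absolute constant.
This is an analogue of the Goldberg--Seymour Theorem on edge-coloring.
We also prove the conjecture of Borodin, Broersma, Glebov and van den Heuvel:
if $\Delta^*$ is large and any two faces share at most $k^*$ vertices, then $\Delta^*+k^*$ colors suffice.
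The same argument shows that the chromatic number of the square of a planar graph
exceeds its fractional chromatic number by at most a constant.
\end{abstract}

\section{Introduction}

The Cyclic Coloring Conjecture of Borodin~\cite{bib-borodin84} is a generalization of the Four Color Theorem that dates from 1984.
A vertex coloring of a plane graph $G$ is {\em cyclic} if no color appears twice on a face;
the notion is due to Ore and Plummer~\cite{bib-ore69}.
Let $\chi_c(G)$ be the least number of colors in such a coloring and let $\Delta^*$ be the largest number of vertices on a face.
The conjecture states that $\chi_c(G)\le\lfloor 3\Delta^*/2\rfloor$.
It holds for $\Delta^*=3$ by the Four Color Theorem,
for $\Delta^*=4$ by a theorem of Borodin~\cite{bib-borodin84}, and
for $\Delta^*=6$ by a theorem of Hebdige and Kr\'al'~\cite{bib-hebdige16}.
Sanders and Zhao~\cite{bib-sanders01} proved the bound $\lceil 5\Delta^*/3\rceil$, and
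Amini, Esperet and van den Heuvel~\cite{bib-amini13} proved the bound $(3/2+o(1))\Delta^*$.

The standard examples that need $\lfloor 3\Delta^*/2\rfloor$ colors are very special:
they have three faces, any two of which share about half of their vertices.
This raises the question of what forces a given plane graph to need many more than $\Delta^*$ colors.
Borodin, Broersma, Glebov and van den Heuvel~\cite{bib-borodin07} introduced the parameter $k^*$,
the largest number of vertices shared by two faces.
They proved that $\chi_c(G)\le\max\{\Delta^*+3k^*+2,\Delta^*+14\}$ for $\Delta^*\ge 5$, and
they conjectured that $\chi_c(G)\le\Delta^*+k^*$ whenever $\Delta^*$ and $k^*$ are large enough.

The two conjectures mirror the theorems of Shannon and Vizing on edge-coloring multigraphs.
For edge-coloring, the corresponding question is answered by the Goldberg--Seymour Theorem~\cite{bib-chen25,bib-chen24}:
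up to one color, the only obstacles are vertices of large degree and dense sets of odd size.
We show that cyclic coloring behaves in the same way.
Table~\ref{tab-bounds} compares our bounds with the earlier ones.

\begin{table}
\begin{center}
\begin{tabular}{|l|l|c|}
\hline
Upper bound & Plane graphs & Source\\
\hline
$\lceil 5\Delta^*/3\rceil$ & all & \cite{bib-sanders01}\\
$(3/2+o(1))\Delta^*$ & all & \cite{bib-amini13}\\
$\max\{\Delta^*,\Gamma\}+C$ & all & Theorem~\ref{thm-main}\\
\hline
$\Delta^*+1$ & $3$-connected, $\Delta^*\ge 60$ & \cite{bib-enomoto01}\\
$\Delta^*+1$ & $\Delta^*\ge Ck^*$ & Theorem~\ref{thm-plusone}\\
\hline
$\max\{\Delta^*+3k^*+2,\Delta^*+14\}$ & $\Delta^*\ge 5$ & \cite{bib-borodin07}\\
$\Delta^*+k^*$ & $\Delta^*$ large & Theorem~\ref{thm-bbgh}\\
\hline
\end{tabular}
\end{center}
\caption{Upper bounds on the cyclic chromatic number.}
\label{tab-bounds}
\end{table}

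For a set $A$ of faces, let $K_A$ be the set of vertices incident with at least two faces of $A$.
If $|A|$ is odd, then a cyclic coloring uses each color at most $(|A|-1)/2$ times on $K_A$.
Hence, the quantities
$$\Gamma_3=\max_{|A|=3}|K_A|\qquad\mbox{and}\qquad
  \Gamma_{\ge5}=\max_{|A|\ge 5\ \mathrm{odd}}\frac{2|K_A|}{|A|-1}$$
are lower bounds on $\chi_c(G)$, and so is $\Gamma=\max\{\Gamma_3,\Gamma_{\ge5}\}$.
Maxima over empty sets are taken to be zero.
Our main result is the following.

\begin{theorem}
\label{thm-main}
There is a constant $C$ such that every plane graph $G$ satisfies
$$\max\{\Delta^*,\Gamma\}\le\chi_c(G)\le\max\{\Gamma_3,\;\Delta^*+C,\;\Gamma_{\ge5}+C\}.$$
\end{theorem}

\noindent
So, the cyclic chromatic number of every plane graph is determined up to an additive constant.
Since no constant is added to $\Gamma_3$ and $\Gamma_{\ge5}\le 5\Delta^*/4$,
it is determined exactly, as $\chi_c(G)=\Gamma_3$, whenever it exceeds $5\Delta^*/4+C$.
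As $\Gamma_3\le\lfloor 3\Delta^*/2\rfloor$, the Cyclic Coloring Conjecture for large $\Delta^*$ is a special case.
Our constants are very large, and we obtain nothing new for small values such as $\Delta^*=5$.

The additive constant can be replaced by one when faces have small intersections.
This was known for $3$-connected graphs~\cite{bib-borodin02,bib-enomoto01}, where $k^*=2$,
and wheels show that one is best possible.

\begin{theorem}
\label{thm-plusone}
There is a constant $C$ such that every plane graph $G$ satisfies $\chi_c(G)\le\max\{\Delta^*+1,Ck^*\}$.
\end{theorem}

The two theorems together prove the conjecture from~\cite{bib-borodin07}, without the assumption that $k^*$ is large.

\begin{theorem}
\label{thm-bbgh}
There is a constant $\Delta_0$ such that every plane graph $G$ with $\Delta^*\ge\Delta_0$ satisfies $\chi_c(G)\le\Delta^*+k^*$.
\end{theorem}

\noindent
Jendrol' and Sot\'ak~\cite{bib-jendrol21} conjectured this bound for all subdivisions of $3$-connected plane graphs,
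so their conjecture holds for large $\Delta^*$.

The literal analogue $\chi_c(G)\le\max\{\Delta^*+1,\lceil\Gamma\rceil\}$ of the Goldberg--Seymour Theorem
fails for arbitrarily large $\Delta^*$.
Join two vertices $x$ and $y$ by five paths with $m$ inner vertices each, where $m\ge 4$ is even.
In each of two non-consecutive faces, join the two neighbors of $x$ by an edge and do the same for $y$.
The resulting graph has $\Delta^*=2m+2$ and $\Gamma=5m/2+1$.
However, $x$ and $y$ need colors of their own and every other color is used at most twice, so $\chi_c(G)\ge 5m/2+2$.

Cyclic coloring is closely related to coloring the square $G^2$ of a graph $G$,
in which vertices at distance at most two in $G$ are adjacent.
Wegner's Conjecture states that $\chi(G^2)\le\lfloor 3\Delta/2\rfloor+1$ for planar graphs with maximum degree $\Delta\ge 8$.
It was proven asymptotically by Havet, van den Heuvel, McDiarmid and Reed~\cite{bib-havet08}, and
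recently for all large $\Delta$ by Lu and Wang~\cite{bib-lu26}.
Our proofs cover squares too.
Below, $\chi_f$ is the fractional chromatic number and $\omega$ is the clique number; planar graphs are covered by the case $t=3$.

\begin{theorem}
\label{thm-square}
For every $t\ge 3$, there is a constant $C$ such that
every graph $G$ with maximum degree $\Delta$ and no $K_{3,t}$ minor satisfies
$$\chi(G^2)\le\chi_f(G^2)+C\qquad\mbox{and}\qquad\chi(G^2)\le\max\{\omega(G^2),5\Delta/4+C\}.$$
If any two vertices of $G$ have at most $\Delta/C-2$ common neighbors, then $\chi(G^2)\le\Delta+2$.
\end{theorem}

\noindent
Cranston~\cite{bib-cranston24} showed that $\omega(G^2)\le\lfloor 3\Delta/2\rfloor+1$ for planar graphs with $\Delta\ge 36$,
so the second inequality strengthens the theorem of Lu and Wang.
For large $\Delta$, the bound $\Delta+2$ was known for planar graphs of girth at least five~\cite{bib-bonamy19} and
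for planar graphs without $4$-cycles~\cite{bib-choi20}, in both cases even for list coloring.

\section{Notation}
\label{sec-notation}

We work in a setting that includes both kinds of coloring; it is a variant of the $\Sigma$-colorings from~\cite{bib-amini13}.
Fix an integer $t\ge 3$.
A {\em system} consists of a finite simple graph $H$ with no $K_{3,t}$ minor,
a non-empty set $X\subseteq V(H)$ whose elements are called {\em points}, and
a set $S_v\subseteq X$ for each vertex $v$ of $H$, such that
\begin{itemize}
\item every point of $S_v$ is equal or adjacent to $v$, and
\item $p\in S_p$ for every point $p$.
\end{itemize}
Two distinct points {\em conflict} if some set $S_v$ contains both.
The {\em chromatic number} $\chi$ of the system is the least number of colors needed to color the points so that
conflicting points get different colors.
We write $\Delta$ for the maximum of $|S_v|$, and $\mu$ for the maximum of $|S_u\cap S_v|$ over $u\ne v$.
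For $A\subseteq V(H)$, let $S_A$ be the union of the sets $S_v$ with $v\in A$, and
let $K_A$ be the set of points that lie in $S_v$ for at least two $v\in A$.
The numbers $\Gamma_3$ and $\Gamma_{\ge5}$ are defined by the same formulas as before.

We use two known results.
The first is the Goldberg--Seymour Theorem, proven by Chen, Jing and Zang~\cite{bib-chen25};
a shorter proof, which yields a polynomial-time algorithm, was given by Chen, Hao, Yu and Zang~\cite{bib-chen24}.

\begin{theorem}
\label{thm-gs}
Let $M$ be a loopless multigraph and $k$ an integer larger than its maximum degree.
If every set of $n$ vertices, where $n\ge 3$ is odd, spans at most $k(n-1)/2$ edges,
then $M$ has a proper edge-coloring with $k$ colors.
\end{theorem}

The second concerns the weak coloring numbers of Kierstead and Yang~\cite{bib-kierstead03}.
Given a linear order of $V(H)$, let $W(v)$ be the set of vertices $u$ that are joined to $v$
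by a path of length at most $12$ whose smallest vertex is $u$.
Note that $v\in W(v)$, and that replacing paths by walks gives the same set.
Since $H$ has no $K_{t+3}$ minor,
a theorem of van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich and Siebertz~\cite{bib-heuvel17} gives the following.

\begin{theorem}
\label{thm-order}
Let $w=25t\binom{t+13}{12}$.
There is a linear order of $V(H)$ such that $|W(v)|\le w$ for every vertex $v$.
\end{theorem}

We fix such an order for each system, and vertices are always compared in this order.
The next lemma exploits the excluded minor directly.

\begin{lemma}
\label{lm-three}
Let $a$, $b$ and $u$ be distinct vertices of $H$, let $r\ge 1$, and let $Y\subseteq S_a\cap S_b$.
If every point of $Y\setminus\{a,b\}$ is at distance at most $r$ from $u$ in $H-\{a,b\}$, then $|Y|\le rt+2$.
\end{lemma}

\begin{proof}
The points of $Y\setminus\{a,b,u\}$ are adjacent to both $a$ and $b$.
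If $t$ of them were at the same distance $i$ from $u$ in $H-\{a,b\}$,
then contracting the ball of radius $i-1$ around $u$ in this graph would exhibit a $K_{3,t}$ minor of $H$.
Hence, $|Y|\le 3+r(t-1)\le rt+2$.
\end{proof}

We set $\tau=t+2$. The case $r=1$ of the lemma gives
\begin{equation}
|S_a\cap S_b\cap S_u|\le\tau\qquad\mbox{for all distinct $a$, $b$ and $u$.}
\label{eq-three}
\end{equation}

\section{Overview of the proof}

We prove the following two theorems about systems.

\begin{theorem}
\label{thm-system}
There is a constant $C$, depending only on $t$, such that every system satisfies
$\chi\le\max\{\Gamma_3,\Delta+C,\Gamma_{\ge5}+C\}$.
\end{theorem}

\begin{theorem}
\label{thm-small}
There is a constant $C$, depending only on $t$, such that every system satisfies
$\chi\le\max\{\Delta+1,C\mu\}$.
\end{theorem}

To deduce Theorems~\ref{thm-main} and~\ref{thm-plusone},
let $H$ be the vertex-face incidence graph of a plane graph $G$.
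It is planar, so we can take $t=3$.
The points are the vertices of $G$, the set $S_f$ consists of the vertices incident with the face $f$, and
$S_p=\{p\}$ for each point $p$.
Then $\chi=\chi_c(G)$, $\Delta=\Delta^*$ and $\mu=\max\{k^*,1\}$;
the case $k^*=0$ is trivial since then $\chi_c(G)=\Delta^*$.
If a set $A\subseteq V(H)$ of odd size contains a point,
then $2|K_A|\le(|A|-1)\Delta+1$, and so $2|K_A|\le(|A|-1)\Delta$ by parity.
Such sets therefore do not affect the bound in Theorem~\ref{thm-system}, and both theorems follow.
The same argument, with a larger $t$, applies to graphs embedded in any fixed surface.

To deduce Theorem~\ref{thm-square}, let $H=G$, let all vertices be points, and let $S_v$ be the closed neighborhood of $v$.
The parameters $\Delta$, $\Gamma_3$ and $\Gamma_{\ge5}$ of this system are at most $\chi_f(G^2)$,
because an independent set of $G^2$ has at most one vertex in $S_v$ and at most $\lfloor|A|/2\rfloor$ vertices in $K_A$.
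Moreover, $\Gamma_3\le\omega(G^2)$ and $\Gamma_{\ge5}\le 5\Delta/4$.
Finally, $\Delta$ exceeds the maximum degree of $G$ by one, and
$\mu$ exceeds the largest number of common neighbors of two vertices by at most two.

We now outline the proof of Theorem~\ref{thm-system}.
In Section~\ref{sec-multi}, we regard a point as an edge that joins the first two sets containing it,
and we color the edges of the resulting multigraph by Theorem~\ref{thm-gs}.
This coloring ignores many conflicts, possibly some at every point of a set $S_v$, so it only serves as a plan.
In Section~\ref{sec-color}, we go through the sets in order and color their points greedily,
permuting the planned colors among parallel edges.
We show that the deviation from the plan stays bounded at each set,
and that the points left over can be colored with a bounded number of spare colors.
Triples $T$ with large $K_T$ may need all the colors.
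Each of them is treated as a single vertex of the multigraph, and the points of $K_T$ are colored separately.
Theorems~\ref{thm-small} and~\ref{thm-bbgh} are proven in Section~\ref{sec-small}.

Reductions to edge-coloring have been used before.
In~\cite{bib-amini13,bib-havet08,bib-lu26}, a list edge-coloring extends a partial coloring of a minimal counterexample,
and in~\cite{bib-jendrol21}, the vertices of degree two are colored as edges with a separate set of colors.
Dense triples are also treated separately by Lu and Wang~\cite{bib-lu26},
who reuse colors inside a triple in the same way as we do in Step~4 of our procedure.

\section{The auxiliary multigraph}
\label{sec-multi}

We fix a system throughout Sections~\ref{sec-multi} and~\ref{sec-color}.
Let $\Lambda=\max\{\Delta,\lceil\Gamma_{\ge5}\rceil\}$, and set
$$c_1=w+5\tau w^3,\qquad c_2=3w(9t+2)\qquad\mbox{and}\qquad L=c_1+c_2.$$

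\subsection{Dense triples and clusters}

A set $T=\{a,b,c\}$ of three vertices of $H$ is a {\em dense triple} if $|K_T|>\Lambda+L$.
Since $|K_T|=|S_a|-|S_a\setminus K_T|+|(S_b\cap S_c)\setminus S_a|$, a dense triple satisfies
\begin{equation}
|(S_b\cap S_c)\setminus S_a|>|S_a\setminus K_T|+L.
\label{eq-opposite}
\end{equation}
It also satisfies
\begin{equation}
|S_T\setminus K_T|\le 3\Delta-2|K_T|<\Delta-2L.
\label{eq-outer}
\end{equation}

\begin{lemma}
\label{lm-disjoint}
Any two distinct dense triples are disjoint.
\end{lemma}

\begin{proof}
Let $T$ and $T'$ be dense triples.
If $|T\cap T'|=1$, then each point of $K_T\cap K_{T'}$ lies in at least three of the five sets $S_v$ with $v\in T\cup T'$.
By (\ref{eq-three}), we get $|K_{T\cup T'}|\ge|K_T|+|K_{T'}|-10\tau>2\Lambda$, which contradicts $\Gamma_{\ge5}\le\Lambda$.

Suppose that $T=\{a,b,c\}$ and $T'=\{a,b,c'\}$ with $c\ne c'$.
Each point of $K_T\cup K_{T'}$ lies in $S_a$ or in $S_b$, and
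a point of $K_T\cap K_{T'}$ that lies in only one of them belongs to $S_c\cap S_{c'}$.
Hence, $|K_T|+|K_{T'}|\le|S_a|+|S_b|+2\tau\le 2\Lambda+2\tau$, which is again a contradiction.
\end{proof}

By Lemma~\ref{lm-disjoint}, we can partition $V(H)$ into the dense triples and one-element sets.
We call the parts {\em clusters}; note that $K_B=\emptyset$ if $|B|=1$.
The smallest vertex of a cluster $B$ is denoted by $\ell(B)$, and we write $B'<B$ if $\ell(B')<\ell(B)$.
Let $\WW(B)$ be the set of clusters $B'$ with $\ell(B')\in W(\ell(B))$.
It contains $B$ and has at most $w$ elements.

Two points are {\em close} if they both lie in $S_B$ for some cluster $B$.
Let $P_B$ be the set of points $p$ such that $B$ is the first cluster with $p\in S_B$.
Each point lies in exactly one of the sets $P_B$.
Since $p\in S_p$, the first such cluster is no later than the cluster that contains the vertex $p$. Hence,
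\begin{equation}
p\ge\ell(B)\qquad\mbox{for every $p\in P_B$.}
\label{eq-late}
\end{equation}

\begin{lemma}
\label{lm-walk}
Let $B$ be a cluster, let $p\in S_B$, and let $U$ be a set of at most two vertices that is disjoint from $B\cup\{p\}$.
Then $H-U$ contains a walk of length at most three from $p$ to $\ell(B)$
in which every vertex other than $p$ is at least $\ell(B)$.
\end{lemma}

\begin{proof}
Choose $v\in B$ with $p\in S_v$. The statement is clear if $v=\ell(B)$.
Otherwise, $B$ is a dense triple, and $|S_v\cap S_{\ell(B)}|>L\ge w+2$ by (\ref{eq-opposite}).
The points of $S_{\ell(B)}$ that are not larger than $\ell(B)$ belong to $W(\ell(B))$.
So, there is a point $x\in S_v\cap S_{\ell(B)}$ with $x>\ell(B)$ and $x\notin U$.
The sequence $p,v,x,\ell(B)$, with consecutive repetitions omitted, is the required walk.
\end{proof}

\begin{lemma}
\label{lm-reach}
Let $B'\le B$ be clusters. Then $B'\in\WW(B)$ in each of the following cases:
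\begin{itemize}
\item[(i)] $S_B\cap S_{B'}$ contains a point $p\ge\ell(B')$, which holds in particular if $S_B$ meets $P_{B'}$;
\item[(ii)] a point $p\in P_B$ is close to a point $q\in P_{B'}$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i), we concatenate the walks from Lemma~\ref{lm-walk} that join $p$ to $\ell(B)$ and to $\ell(B')$.
In case (ii), let $B''$ be a cluster with $p,q\in S_{B''}$; note that $B''\ge B$ since $p\in P_B$.
We concatenate four such walks to go from $\ell(B)$ through $p$, $\ell(B'')$ and $q$ to $\ell(B')$.
In both cases, the resulting walk has length at most $12$ and, using (\ref{eq-late}), its smallest vertex is $\ell(B')$.
\end{proof}

Let $T$ be a dense triple.
A point $p\in K_T\cap P_T$ is {\em special} if we can write $T=\{a,b,c\}$ so that $p\in S_b\cap S_c$ and
one of the following holds:
\begin{itemize}
\item $p\in S_a$, or
\item there are clusters $B'\le T$ and $B''\ne T$ and a point $q\in P_{B'}\setminus(S_b\cup S_c)$ such that $p,q\in S_{B''}$.
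\end{itemize}

\begin{lemma}
\label{lm-special}
If $T$ is a dense triple, then $K_T\cap P_T$ contains at most $c_2$ special points.
\end{lemma}

\begin{proof}
Fix one of the three choices of $\{b,c\}$, and let $p\notin\{b,c\}$ be special for this choice.
All distances are measured in $H-\{b,c\}$.
If $p\in S_a$, then $p$ is at distance at most one from $a$.
Otherwise, let $B'$, $B''$ and $q$ be as in the definition.
Since $q\in S_q$, we have $q\notin\{b,c\}$, and so $p$ is at distance at most six from $q$ by Lemma~\ref{lm-walk}.
If $q\in S_a$, then $p$ is at distance at most seven from $a$.
If $q\notin S_a$, then $B'\ne T$.
In this case, $B'\in\WW(T)$ by Lemma~\ref{lm-reach}, and $p$ is at distance at most nine from $\ell(B')$ by Lemma~\ref{lm-walk}.
We apply Lemma~\ref{lm-three} with $r=9$ to the pair $b,c$ and
to each of the at most $w$ vertices $a$ and $\ell(B')$, $B'\in\WW(T)\setminus\{T\}$.
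This gives at most $w(9t+2)$ special points for each choice of $\{b,c\}$.
\end{proof}

\subsection{Edges and exceptional points}

For clusters $B<B'$, let $E(B,B')$ be the set of points $p\notin K_B\cup K_{B'}$ such that
$B$ and $B'$ are the first two clusters $B''$ with $p\in S_{B''}$.
These sets are pairwise disjoint and $E(B,B')\subseteq P_B$.
Let $M$ be the multigraph whose vertices are the clusters and in which the edges joining $B$ and $B'$ are the points of $E(B,B')$.
A point of $S_B\setminus P_B$ is {\em exceptional for $B$} if it is not an edge of $M$ incident with $B$.
In particular, all points of $K_B\setminus P_B$ are exceptional for $B$.

\begin{lemma}
\label{lm-exceptional}
At most $c_1$ points are exceptional for any cluster $B$.
\end{lemma}

\begin{proof}
The points of $S_B$ that are smaller than $\ell(B)$ belong to $W(\ell(B))$ by Lemma~\ref{lm-walk}, so there are at most $w$ of them.
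Let $p\ge\ell(B)$ be exceptional for $B$, and let $B'<B$ be the cluster with $p\in P_{B'}$.
Since $p\notin E(B',B)$, either $p\in K_{B'}\cup K_B$ or $p\in S_{B''}$ for a cluster $B''$ with $B'<B''<B$.
By Lemma~\ref{lm-reach}(i), the clusters involved belong to $\WW(B)$.
Hence, $p\in S_v$ for at least three of the at most $3w$ vertices $v$ that lie in the clusters of $\WW(B)$.
By (\ref{eq-three}), there are at most $\tau\binom{3w}{3}\le 5\tau w^3$ such points.
\end{proof}

Lemma~\ref{lm-exceptional} and (\ref{eq-outer}) imply that every cluster $B$ satisfies
\begin{equation}
|S_B\setminus(K_B\cap P_B)|\le\Delta.
\label{eq-size}
\end{equation}

\begin{lemma}
\label{lm-plan}
The multigraph $M$ has a proper edge-coloring with $\Lambda+L$ colors.
\end{lemma}

\begin{proof}
The maximum degree of $M$ is at most $\Delta$ by (\ref{eq-size}).
Consider $n$ clusters, where $n\ge 3$ is odd.
Suppose that they span $e$ edges of $M$ and that $j$ of them are dense triples.
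Their union $A$ has $n+2j$ elements.
If $|A|=3$, then $A$ is not a cluster and hence not a dense triple, so $e\le|K_A|\le\Lambda+L$.

Suppose that $|A|\ge 5$.
The set $K_A$ contains the $e$ edges, and it contains $K_T\cap P_T$ for each of the $j$ dense triples $T$.
The sets $K_T\cap P_T$ are pairwise disjoint and contain no edge of $M$,
and each has at least $|K_T|-c_1\ge\Lambda$ points.
Therefore,
$$e+j\Lambda\le|K_A|\le\Lambda(n+2j-1)/2,$$
i.e., $e\le\Lambda(n-1)/2$. The lemma now follows from Theorem~\ref{thm-gs}.
\end{proof}

\section{The coloring procedure}
\label{sec-color}

In this section, we prove Theorem~\ref{thm-system}.
The points are colored in rounds, one for each cluster in increasing order,
and the round of $B$ colors the points of $P_B$.
No color is ever changed.

\subsection{Greedy coloring}

The next lemma shows that a greedy coloring can get stuck only when few points remain.

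\begin{lemma}
\label{lm-greedy}
Let $B$ be a cluster and let $m\ge 1$.
Consider a partial coloring in which only points of the sets $P_{B'}$ with $B'\le B$ are colored, and
no color appears more than twice on any of these sets.
Let $Z\subseteq P_B$ be a set of uncolored points and let $I$ be a set of $|Z|$ colors.
Suppose that for all $p\in Z$ and $\alpha\in I$, there is a cluster $B''$ with $|S_{B''}\cap Z|\le m$
such that $S_{B''}$ contains $p$ and a point of color $\alpha$.
Then $|Z|\le 5w^2m$.
\end{lemma}

\begin{proof}
Let $Q$ be the set of points that have a color from $I$ and are close to a point of $Z$.
By Lemma~\ref{lm-reach}(ii), $|Q|\le 2w|Z|$.
There are at least $|Z|^2$ pairs $(p,q)\in Z\times Q$ such that
$p,q\in S_{B''}$ for a cluster $B''$ with $|S_{B''}\cap Z|\le m$.
For each of them, Lemma~\ref{lm-walk} gives a walk of length at most six from $p$ through $\ell(B'')$ to $q$
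whose smallest vertex is $p$, $q$ or $\ell(B'')$.
So, $p\in W(q)$, $q\in W(p)$ or $\ell(B'')\in W(q)$.
The first case occurs for at most $w|Q|$ pairs and the second for at most $w|Z|$ pairs.
The third occurs for at most $wm|Q|$ pairs,
since there are at most $w$ choices of $B''$ for each $q$, and then at most $m$ choices of $p$.
We conclude that
$$|Z|^2\le w|Z|+w(m+1)|Q|\le 5w^2m|Z|.\qedhere$$
\end{proof}

\subsection{Invariants}

We need four more constants, all of which depend only on $t$:
\begin{align*}
c_3&=135\tau w^2, & c_4&=d+5w^2(c_1+c_3+d)+c_2,\\
d&=c_1+wc_3, & s&=w(c_4+18t+6)+1.
\end{align*}
We will color the points with $k=\max\{\Gamma_3,\Lambda+L+s\}$ colors, which proves Theorem~\ref{thm-system} with $C=L+s+1$.
The first $\Lambda+L$ colors are called {\em main} and the others {\em spare}; there are at least $s$ spare colors.
By Lemma~\ref{lm-plan}, we can fix a proper edge-coloring $\varphi$ of $M$ with the main colors.

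A cluster is {\em processed} once its round is over.
For an unprocessed cluster $B$, let $\Phi(B)$ be the set of colors that $\varphi$ assigns to the edges joining $B$ to processed clusters.
Let $D(B)$ be the set of main colors that appear on colored points of $S_B$ and do not belong to $\Phi(B)$.
This set measures the deviation from $\varphi$ at $B$.
We keep the following invariants between rounds.
\begin{itemize}
\item[(I1)] If $B$ is processed, then no color appears twice on a set $S_v$ with $v\in B$,
            and no color appears more than twice on $S_B$.
\item[(I2)] If $B$ is not processed, then no color appears twice on $S_B$.
\item[(I3)] If $B$ is not processed, then $|D(B)|\le x+c_3y$,
            where $x$ is the number of colored points that are exceptional for $B$ and
	    $y$ is the number of processed clusters $B'$ such that $P_{B'}$ meets $S_B$.
\end{itemize}
By Lemmas~\ref{lm-reach}(i) and~\ref{lm-exceptional}, the invariant (I3) implies that $|D(B)|\le d$.
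All three invariants hold at the start, and (I1) implies that the final coloring is a coloring of the system.

\subsection{One round}

We describe the round of a cluster $B$.
In Steps~1--4, the symbols $\Phi$ and $D$ refer to the state at the start of the round.
The round colors no point of $S_{B'}$ with $B'<B$, so (I1) remains true for these clusters.
A color is {\em available} for a point $p$ if no point close to $p$ currently has this color.
Steps~1--3 assign only available colors.
Hence, during these steps, no color appears twice on $S_{B'}$ for any $B'\ge B$,
and the partial coloring is of the kind considered in Lemma~\ref{lm-greedy}.

\medskip
\noindent{\bf Step 1: parallel edges.}
We {\em postpone} each point $p\in E(B,B')$, $B'>B$, such that $\varphi(p)\in D(B)$.
Since $\varphi$ is proper, at most $d$ points are postponed in total.
We then consider the clusters $B'>B$ one at a time.
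Let $E$ be the set of points of $E(B,B')$ that are not postponed.
As long as possible, we give an uncolored point of $E$ an available color from $\varphi(E)$.
Let $Z(B')$ be the set of points of $E$ that remain uncolored. We claim that
\begin{equation}
|Z(B')|\le|\varphi(E(B,B'))\cap D(B')|+c_3.
\label{eq-left}
\end{equation}

Exactly $|Z(B')|$ colors of $\varphi(E)$ have not been used on $E$.
Let $I$ consist of those among them that are not in $D(B')$; it is enough to show that $|I|\le c_3$.
A color $\alpha\in I$ is in neither $\Phi(B)$ nor $\Phi(B')$, because $\varphi$ is proper.
It is in neither $D(B)$ nor $D(B')$ by the choice of $E$ and $I$.
So, $\alpha$ did not appear on $S_B\cup S_{B'}$ at the start of the round.
Nor has it been used in this round, since the sets $\varphi(E(B,B''))$ with $B''>B$ are pairwise disjoint.
Choose $Z\subseteq Z(B')$ with $|Z|=|I|$.
If $p\in Z$ and $\alpha\in I$, then $\alpha$ is not available for $p$.
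Thus, there is a cluster $B''\notin\{B,B'\}$ such that $S_{B''}$ contains $p$ and a point of color $\alpha$.
As $Z\subseteq S_B\cap S_{B'}$, we have $|S_{B''}\cap Z|\le 27\tau$ by (\ref{eq-three}).
Lemma~\ref{lm-greedy} yields $|I|\le 135\tau w^2=c_3$, which proves (\ref{eq-left}).

\medskip
\noindent{\bf Step 2: other main colors.}
Consider the uncolored points of $P_B\setminus K_B$ that are not postponed.
As long as possible, we give one of them an available main color.
Let $Z$ be the set of those that remain uncolored.

If $B'>B$, then each point of $S_{B'}\cap Z$ is exceptional for $B'$ or belongs to $Z(B')$.
So, $|S_{B'}\cap Z|\le c_1+c_3+d$ by (\ref{eq-left}).
If $B'<B$, then $S_{B'}\cap Z$ is empty.
No point of $K_B\cap P_B$ has been colored yet, so at most $\Delta-|Z|$ points of $S_B$ are colored by (\ref{eq-size}).
Hence, there is a set $I$ of $|Z|$ main colors that do not appear on $S_B$.
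None of them is available for any point of $Z$, and this is always caused by a cluster other than $B$.
Lemma~\ref{lm-greedy} yields $|Z|\le 5w^2(c_1+c_3+d)$.

\medskip
\noindent{\bf Step 3: spare colors.}
We take the postponed points, the points of $Z$ and, if $B$ is a dense triple, the special points of $K_B\cap P_B$.
There are at most $c_4$ of them by Lemma~\ref{lm-special} and the bounds above.
We give them available spare colors, one point at a time.

To see that this is possible, we count the points with spare colors that are close to a point $p\in P_B$.
By Lemma~\ref{lm-reach}(ii), they were colored in at most $w$ different rounds.
In each of these rounds, at most $c_4$ points were colored in Step~3.
The only other points that can have spare colors are points $q\in K_T$ colored in Step~4 of the round of a dense triple $T<B$.
For such a triple, $p\notin S_T$.
It follows that $p\notin T$, and that any cluster $B''$ with $p,q\in S_{B''}$ differs from $T$.
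So, if $q$ is close to $p$ and $q\in(S_a\cap S_b)\setminus\{a,b\}$ for distinct $a,b\in T$,
then $q$ is at distance at most six from $p$ in $H-\{a,b\}$ by Lemma~\ref{lm-walk}.
By Lemma~\ref{lm-three}, at most $3(6t+2)$ points of $K_T$ are close to $p$.
In total, at most $w(c_4+18t+6)<s$ spare colors are unavailable for $p$.

If $|B|=1$, then all points of $P_B$ are now colored, the round ends, and (I1) and (I2) hold.

\medskip
\noindent{\bf Step 4: the inside of a dense triple.}
Suppose that $B=\{a,b,c\}$.
At this moment, all points of $S_B\setminus K_B$ are colored,
at most $c_1+c_2=L$ points of $K_B$ are colored, and no color appears twice on $S_B$.
By (\ref{eq-opposite}), we can give each color of $S_a\setminus K_B$ to one uncolored point of $(S_b\cap S_c)\setminus S_a$.
We do the same with $b$ and with $c$ in the role of $a$.
Every color that appears on $S_B$ now appears exactly once on $K_B$.
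Since $|K_B|\le\Gamma_3\le k$, we can give the remaining points of $K_B$ distinct colors, main or spare, that do not yet appear on $S_B$.

No color appears more than twice on $S_B$.
If a color appears twice, then, up to symmetry,
it appears on a point of $S_a\setminus(S_b\cup S_c)$ and on a point of $(S_b\cap S_c)\setminus S_a$.
Hence, (I1) holds for $B$.
To verify (I2), let $p$ be a point colored in this step, say $p\in S_b\cap S_c$,
and let $q$ be another colored point such that $p,q\in S_{B''}$ for a cluster $B''>B$.
Since $p$ is not special, we have $q\in S_b\cup S_c$.
So, the colors of $p$ and $q$ differ by (I1).

\medskip
It remains to verify (I3) for each cluster $B'>B$ at the end of the round.
Nothing changes if $P_B$ does not meet $S_{B'}$.
Otherwise, $y$ increases by one.
The colors of $\varphi(E(B,B'))$ are added to $\Phi(B')$, so $|\varphi(E(B,B'))\cap D(B')|$ colors leave $D(B')$.
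Each newly colored point of $S_{B'}$ is exceptional for $B'$ or lies in $E(B,B')$.
The points of $E(B,B')$ colored in Step~1 have colors from $\varphi(E(B,B'))$, and the postponed points have spare colors.
Therefore, a color can enter $D(B')$ only through an exceptional point or a point of $Z(B')$.
By (\ref{eq-left}), the size of $D(B')$ grows by at most $c_3$ plus the increase of $x$.
So, (I3) is preserved, and the proof of Theorem~\ref{thm-system} is complete.

We remark that for fixed $t$, the proof gives a polynomial-time algorithm that uses at most $\chi+C$ colors.
The order in Theorem~\ref{thm-order} is constructed in~\cite{bib-heuvel17} by repeated breadth-first search,
and $\varphi$ can be found by the algorithm from~\cite{bib-chen24}.
There is no need to compute $\Gamma_{\ge5}$:
one tries every integer between $\Delta$ and $|X|$ as $\Lambda$ and keeps the best coloring found.

\section{Small intersections}
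\label{sec-small}

In this section, we prove Theorem~\ref{thm-small} and then deduce Theorem~\ref{thm-bbgh}.
Clusters are not used here.
We can assume that $\mu\ge 1$, since $\chi=\Delta$ otherwise.
The following lemma is the reason why one extra color is enough.

\begin{lemma}
\label{lm-two}
If $q$ and $q'$ are distinct points outside $S_v$, then at most $3t\mu$ points of $S_v$ conflict with both $q$ and $q'$.
\end{lemma}

\begin{proof}
Note that $v\notin\{q,q'\}$, because $q\in S_q$ and $q'\in S_{q'}$.
Let $Y$ be the set of points of $S_v\setminus(S_q\cup S_{q'}\cup\{v\})$ that conflict with both $q$ and $q'$.
We have left out at most $2\mu+1\le 3\mu$ points of $S_v$, so it suffices to show that $|Y|\le 3(t-1)\mu$.

For $p\in Y$, choose vertices $h$ and $h'$ with $p,q\in S_h$ and $p,q'\in S_{h'}$, and let $J_p=\{p,h,h'\}$.
The set $J_p$ induces a connected subgraph of $H$, it contains none of $v$, $q$ and $q'$, and it contains a neighbor of each of them.
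If $x\in J_p$, then $p\in S_x\cap S_v$, so each vertex lies in at most $\mu$ of the sets $J_p$.
Hence, we can greedily choose at least $|Y|/(3\mu)$ pairwise disjoint sets $J_p$.
Since $H$ has no $K_{3,t}$ minor, their number is at most $t-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-small}]
Let $n=20w$, $C=6tw^2n^2$ and $k=\max\{\Delta+1,C\mu\}$.
A point outside $S_v$ is a {\em satellite} of $v$ if it conflicts with more than $k/(10w)$ points of $S_v$.
Each vertex $v$ has fewer than $n$ satellites,
as otherwise Lemma~\ref{lm-two} would give $|S_v|>2k-3t\mu\binom{n}{2}\ge k$.

Let $S^+_v$ consist of $S_v$ and the satellites of $v$, and
let $R_v$ be the set of points $p$ such that $v$ is the smallest vertex with $p\in S^+_v$.
If $p\in R_v$ and $p\in S_h$, then $h\ge v$; in particular, $p\ge v$.
Each $p\in R_v$ is joined to $v$ by a walk of length at most three with no vertex smaller than $v$.
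This is clear if $p\in S_v$.
If $p$ is a satellite, then it conflicts with more than $w$ points of $S_v$, so one of them, say $q$, is larger than $v$.
We then use the sequence $p,h,q,v$, where $p,q\in S_h$.
By concatenating walks, we see that if $u\le v$ and a point of $R_v$ conflicts with a point of $R_u$, then $u\in W(v)$.

We color the sets $R_v$ with $k$ colors in increasing order of $v$.
A color is {\em free} for a point if it is not used on any conflicting point.
If $p\in R_v$ and $u<v$, then $p\notin S^+_u$, and so $p$ conflicts with at most $k/(10w)+n$ points of $R_u$.
Hence, $p$ conflicts with at most $k/10+wn\le k/2$ points that are satellites of $v$ or lie in a set $R_u$ with $u<v$.
We first color the satellites of $v$ that lie in $R_v$ greedily.
After that, each point of $Z=R_v\cap S_v$ has at least $k/2$ free colors,
and we need to give the points of $Z$ distinct free colors.

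If this is impossible, then by Hall's Theorem, there is a non-empty set $Y\subseteq Z$ such that
fewer than $|Y|$ colors are free for at least one point of $Y$.
In particular, $|Y|>k/2$.
At least $k-|S_v\setminus Z|\ge|Y|+1$ colors do not appear on $S_v$,
so two of them, $\alpha$ and $\beta$, are free for no point of $Y$.
Each color appears at most $n$ times on each set $R_u$.
Hence, at most $wn$ points of color $\alpha$ and at most $wn$ points of color $\beta$ conflict with a point of $Y$,
and none of them lies in $S_v$.
Each point of $Y$ conflicts with a point of each of the two colors.
Lemma~\ref{lm-two} now gives $|Y|\le 3t\mu w^2n^2\le k/2$, a contradiction.
\end{proof}

The last lemma bounds the densities of a plane graph in terms of $\Delta^*$ and $k^*$.

\begin{lemma}
\label{lm-density}
Every plane graph satisfies $\Gamma_3\le\Delta^*+k^*$ and $\Gamma_{\ge5}\le\Delta^*+9k^*/10$.
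\end{lemma}

\begin{proof}
If $A$ consists of three faces, then each vertex of $K_A$ is incident with the first face or with both of the others.
This gives the first bound.

Let $A$ be a set of $n\ge 5$ faces, and assign to each vertex of $K_A$ a pair of faces of $A$ incident with it.
The assigned pairs form a simple graph on $A$ that is a minor of the vertex-face incidence graph, and hence is planar.
So, $|K_A|\le(3n-6)k^*$. Since also $2|K_A|\le n\Delta^*$, we get
$$\frac{2|K_A|}{n-1}=\frac{2|K_A|}{n}+\frac{2|K_A|}{n(n-1)}\le\Delta^*+\frac{6(n-2)}{n(n-1)}\,k^*\le\Delta^*+\frac{9}{10}\,k^*.\qedhere$$
\end{proof}

Let $C$ be a constant for which both Theorems~\ref{thm-main} and~\ref{thm-plusone} hold,
and let $G$ be a plane graph with $\Delta^*\ge\Delta_0=10C^2$.
If $k^*=0$, then $\chi_c(G)=\Delta^*$.
If $1\le k^*\le 10C$, then $\chi_c(G)\le\Delta^*+1$ by Theorem~\ref{thm-plusone}.
If $k^*>10C$, then each of the three terms in the upper bound of Theorem~\ref{thm-main} is at most $\Delta^*+k^*$ by Lemma~\ref{lm-density}.
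This proves Theorem~\ref{thm-bbgh}.

\end{document}
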